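# SMALL POINTS ON SUBVARIETIES OF ABELIAN VARIETIES OVER FUNCTION FIELDS

Claude

*Autonomous unpublished manuscript*

## Introduction

This paper proves the effective Bogomolov conjecture, with the optimal dependence on the subvariety, for abelian varieties with large monodromy over a complex function field.

Let $K$ be the function field of a smooth complex projective curve $B$, let $A$ be an abelian variety over $K$ of dimension $g\ge2$, and let $L$ be a symmetric ample line bundle on $A$, with Néron–Tate height $\hat h$. To a subvariety $V\subsetneq A$ defined over $\bar K$ one attaches two numbers. The *essential minimum* $\mu(V)$ is the infimum of those $\epsilon$ for which the points of height $\le\epsilon$ are Zariski dense in $V$. The *obstruction index* is
$$\omega(V)=\min\{\,k\ge1 \mid \text{a non-zero section of } L^k \text{ vanishes on } V\,\}.$$
The effective Bogomolov conjecture, formulated for tori by Amoroso and David [AD], predicts that $\mu(V)\ge c/\omega(V)$, with $c>0$ independent of $V$, when $V$ lies in no translate of a proper algebraic subgroup. Over a function field one must also assume that $A$ has no isotrivial factor.

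Over number fields, David and Philippon [DP] gave bounds polynomial in $\deg V$. The predicted bound was obtained up to logarithms for tori in [AD] and [AV], and for abelian varieties by Galateau [Ga] under a hypothesis on ordinary primes. Over function fields, the positivity of $\mu(V)$ is due to Gubler [Gu] in the totally degenerate case, to Gao–Habegger [GH] and Cantat–Gao–Habegger–Xie [CGHX] in characteristic zero, and to Xie–Yuan [XY] in general. Quantitative results for a curve in its Jacobian appear in [Ci], [LSW] and [Yu]. We know of no earlier proof of the predicted bound over a complex function field. Our main result is the following.

**Theorem 1.** *Assume that the monodromy group of $A$ is Zariski dense in $\mathrm{Sp}_{2g}$. Then there is a constant $C=C(A,L)$ such that every subvariety $V\subsetneq A$ of dimension $d\ge1$ satisfies*
$$\#\Big\{P\in V(\bar K)\ \Big|\ \hat h(P)\le \frac1{C\,\omega(V)}\Big\}\ \le\ C\,\omega(V)^d\deg V .$$
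*In particular $\mu(V)\ge 1/(C\,\omega(V))$.*

The constant does not depend on the height of $V$ or on its field of definition, and both bounds have the best possible order (Example 4.3). The hypothesis holds, for instance, for the Jacobian of a general pencil of plane curves of degree at least four ([De], 5.10).

More generally, we attach to an arbitrary $A$ an integer $\rho<g$, which vanishes in the situation of Theorem 1, and we prove the lower bound on $\mu(V)$ whenever $\dim V>\rho$. This falls short of the conjecture when $\rho>0$. For a product of elliptic curves, in particular, we obtain nothing.

In terms of the degree alone, the theorem reads:

**Corollary 2.** *In the situation of Theorem 1 there is a constant $C$ such that $V$ contains at most $C(\deg V)^{g/(g-d)}$ points of height at most $C^{-1}(\deg V)^{-1/(g-d)}$.*

It also shows that a cluster of points imposes about as many conditions on divisors as a general set of the same size:

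**Corollary 3.** *In the situation of Theorem 1 there is a constant $c>0$ with the following property. If $P_1,\dots,P_m\in A(\bar K)$ are distinct and $\hat h(P_i-P_1)\le c\,m^{-1/g}$ for all $i$, then no divisor in $|L^k|$ with $k<c\,m^{1/g}$ contains all the $P_i$.*

The proof has an analytic half and an algebraic half. The first uses the Betti form of Mok [Mo], as in [CGHX]. Over a disc in $B$ the fibres of $A$ become a single real torus with a varying complex structure, and the height of a subvariety $W$ controls the speed at which the fibres of $W$ move in this torus. The main new point is, informally:

> A slowly moving submanifold can change the distribution of its tangent planes quickly only if it is highly curved. But the tangent planes of $W$ have to remain complex. So the height of $W$ is at least a constant divided by its mean curvature energy, which is measured by the degree of its Gauss map.

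See Proposition 2.2 for the precise statement.

The second half converts this estimate into equations of low degree for the small points. We construct an auxiliary section on $W$ and differentiate it along vector fields of bounded height, which shows that it has large multiplicity at those points. Trading multiplicity for degree in this way is the device of [Fa] and [EKL], §2. Multiplier ideals then produce a single equation, as in [EV], and the descent of Amoroso and Viada [AV] finishes the proof.

We collect facts about models and equations in §1, and prove the curvature estimate in §2. The main theorem is established in §3. The corollaries and an example occupy §4.

## §0. Notation and Conventions.

(0.1). Subvarieties of $A$ are closed, irreducible and defined over $\bar K$. Points and sections of $L^k$ are also taken over $\bar K$. We write $\deg W=L^{\dim W}\cdot W$, and $I_k(W)\subset H^0(A,L^k)$ for the space of sections vanishing on $W$. Its codimension is denoted $H_W(k)$.

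(0.2). Replacing $L$ by $L^3$ affects only the constants in our statements. So we assume that $L$ embeds $A$ as a projectively normal subvariety of $\mathbf P^n$ [Ko]. All constants are positive and depend only on $(A,L)$ and on choices made once for this pair. Unnumbered constants $c,C$ may change from line to line.

(0.3). If $B'\to B$ is a cover of smooth connected projective curves of degree $e$, then degrees of bundles on $B'$, and top intersection numbers on varieties over $B'$, are always divided by $e$. We write $\mu_{\min}$ for the least Harder–Narasimhan slope. With this normalization $\mu_{\min}$ is unchanged by finite pull-back, and it is additive on tensor products ([La], §6.4).

## §1. Models and Equations.

Let $\pi:\mathcal A\to B$ be a resolution of the closure of $A$ in $\mathbf P^n\times B$. We take it to be an isomorphism over an open set $B^0$ above which this closure is an abelian scheme. Let $\mathcal L$ be the pull-back of a very ample bundle on $\mathbf P^n\times B$ extending $L$. Thus $\mathcal L$ is nef and big.

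Fix a closed coordinate disc $\Delta\subset B^0$. Over $\Delta$ the groups $H_1(A_b,\mathbf Z)$ are identified with one lattice in a real vector space $U$ of dimension $2g$. This gives a diffeomorphism
$$\pi^{-1}(\Delta)\cong\Delta\times \big(U/H_1(A_b,\mathbf Z)\big)$$
whose horizontal slices are holomorphic. The complex structure on the tangent space $\mathbf C\oplus U$ at a point over $b$ is therefore $i\oplus J_b$, where $J_b$ is the complex structure of $A_b$.

**Definition 1.1.** The *flat rank* $\rho$ of $A$ is the largest integer $d<g$ such that some real subspace of $U$ of dimension $2d$ is stable under $J_b$ for every $b\in\Delta$.

**Lemma 1.2.** *If the monodromy of $A$ is Zariski dense in $\mathrm{Sp}(U)$, then $\rho=0$.*

**Proof.** The $J_b$ lie in $\mathfrak{sp}(U)$ and depend real-analytically on a point of the universal cover of $B^0$. So their span over $\Delta$ equals their span over the whole cover, and is stable under conjugation by the monodromy. Since $\mathfrak{sp}(U)$ is simple, this span is all of $\mathfrak{sp}(U)$, which acts irreducibly on $U$. ∎

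For $N\ge1$, let $p_N:\mathcal A_N\to\mathcal A$ be the normalization of $\mathcal A$ in the extension of function fields defined by multiplication by $N$. Over $B^0$ we identify $\mathcal A_N$ with $\mathcal A$, so that $p_N=[N]$. We again write $\pi$ for the map to $B$. The bundle $\mathcal L_N=p_N^*\mathcal L$ is a model of $L^{N^2}$.

A point $P\in A(\bar K)$ defines a morphism $B'\to\mathcal A_N$ for some cover $B'$. The Weil height attached to $\mathcal L$ differs from $\hat h$ by a bounded function, so there is an integer $C_0$ with
$$\deg P^*\mathcal L_N\le N^2\hat h(P)+C_0\qquad\text{for all } N \text{ and } P. \tag{1.3}$$

Fix a $K$-basis $\partial_1,\dots,\partial_g$ of the invariant vector fields on $A$.

**Lemma 1.4.** *There are an effective divisor $G$ on $B$ and a constant $C_1$, both independent of $N$, such that:*

(1.4.1). *Each $\partial_j$ extends to an $\mathcal O_B$-linear derivation $\mathcal O_{\mathcal A_N}\to\mathcal O_{\mathcal A_N}(\pi^*G)$.*

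(1.4.2). $\mu_{\min}(\pi_*\mathcal L_N^2)\ge-C_1$.

**Proof.** Let $S$ be the reduced divisor $B-B^0$. Let $\eta$ be the wedge product of an invariant volume form on $A$ with a non-zero rational $1$-form on $B$. Its divisor on $\mathcal A$ is vertical. Choose $G$ so large that $\operatorname{div}\eta\le\pi^*(G-S)$ and that each $\partial_j$ is a section of $T_{\mathcal A}(\pi^*(G-S))$.

If $\tau$ is a local equation of $G$, then $\tau\partial_j$ vanishes along the branch locus of $p_N$. At a general point of a ramification divisor the cover has the form $x=y^m$, and $x\,\partial/\partial x$ lifts to $m^{-1}y\,\partial/\partial y$. So the lift of $\tau\partial_j$ is regular in codimension one, and hence everywhere by normality. This lift is $N^{-1}\tau\partial_j$, which proves (1.4.1).

By the ramification formula, $\operatorname{div}(p_N^*\eta)\le\pi^*G$. Let $f:Y\to\mathcal A_N$ be a resolution which is an isomorphism over $B^0$. Division by $p_N^*\eta$ embeds
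$$E'=(\pi f)_*\big(\mathcal O_Y(K_Y)\otimes f^*\mathcal L_N^2\big)$$
as a subsheaf of full rank in $(\pi_*\mathcal L_N^2)(G)$. Kawamata–Viehweg vanishing and the Leray spectral sequence give $H^1(B,E')=0$. Every quotient bundle of $E'$ then has vanishing $H^1$, and so has slope $\ge-1$ by Riemann–Roch. Thus (1.4.2) holds with $C_1=1+\deg G$. ∎

The remaining facts concern only the variety $A$ over $\bar K$. We use the following standard consequence of Nadel vanishing and Castelnuovo–Mumford regularity ([La], §9.4).

**Lemma 1.5.** *Let $\mathfrak a\ne0$ be an ideal sheaf with $\mathfrak a\otimes L^k$ globally generated, let $D\equiv\ell L$ be an effective $\mathbf Q$-divisor, and let $t\ge0$ be rational. Then $\mathcal J(\mathfrak a^t\cdot D)\otimes L^m$ is globally generated for $m\ge tk+\ell+g+1$.* ∎

Say that $W$ is *isolated in degree $\delta$* if it is an irreducible component of the common zero locus of some sections of $L^\delta$. For $W$ of dimension $d\ge1$, put
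$$\kappa(W)=\frac{\Gamma^*\mathcal O(1)\cdot L^{d-1}}{\deg W}.$$
Here $\Gamma$ is the Gauss map to the Grassmannian of $d$-planes in $\operatorname{Lie}A$, the bundle $\mathcal O(1)$ is the Plücker bundle, and the intersection number is computed on a resolution of $W$ on which $\Gamma$ is a morphism.

**Lemma 1.6.** *Let $W\subsetneq A$ be isolated in degree $\delta$, of dimension $d\ge1$. Then for $k\ge3g\delta$ the space $I_k(W)$ generates the ideal of $W$ at its generic point. Moreover $\kappa(W)\le3g^2\delta$.*

**Proof.** Put $r=g-d$. Let $\mathfrak a$ be the ideal generated by the given sections, and let $t\le r$ be its log canonical threshold at the generic point of $W$. At that point $\mathcal J(\mathfrak a^t)$ is a proper radical ideal whose zeros lie in $W$, so it is the ideal of $W$. The first assertion now follows from Lemma 1.5.

Take $k=3g\delta$, and choose $f_1,\dots,f_r\in I_k(W)$ whose differentials are independent at a general point of $W$. The maximal minors of $(\partial_jf_i)|_W$ are sections of $L^{rk}|_W$ defining $\Gamma$. So $L^{rk}\otimes\Gamma^*\mathcal O(-1)$ is effective on the resolution, and $\kappa(W)\le rk$. ∎

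**Lemma 1.7.** *For every $W$ and every $k\ge1$, one has $H_W(2k)\le3^{n+1}H_W(k)$.*

**Proof.** By projective normality, $H_W(k)$ counts the monomials of degree $k$ outside an initial ideal of $W\subset\mathbf P^n$. If $x^\alpha$ is such a monomial of degree $2k$, round each $\alpha_i/2$ up or down so as to obtain $\alpha'$ with $|\alpha'|=k$. Then $x^{\alpha'}$ divides $x^\alpha$, so it too lies outside the initial ideal. Finally $\alpha-2\alpha'\in\{-1,0,1\}^{n+1}$. ∎

## §2. Curvature and Height.

In this section we bound the height of a subvariety from below in terms of $\kappa$. This is the only place where the flat rank enters.

Let $W$ be a subvariety of dimension $d\ge1$, defined over the function field of a cover $B'\to B$ of degree $e$. Denote by $\mathcal W_N$ its closure in $\mathcal A_N\times_BB'$. The part of $\mathcal W_N$ lying over $\Delta$ does not depend on $N$, and we call it $\mathcal W_\Delta$.

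The polarization is a constant alternating form on $U$. It defines a semipositive $(1,1)$-form $\beta$ on $\pi^{-1}(\Delta)$, the *Betti form*, which satisfies $[N]^*\beta=N^2\beta$. We measure lengths on $A_b$ with the metric $\beta(\cdot,J_b\,\cdot)$. We also fix a Euclidean structure on $U$, with orthonormal coordinates $x^i$. Since $\Delta$ is compact, all these metrics are uniformly comparable.

Choose a resolution $\widetilde{\mathcal W}$ of $\mathcal W_1$ on which the fibrewise Gauss map is a morphism over $B^0$. Call $b\in\Delta$ *good* if, at each $b'\in B'$ above $b$, the cover $B'\to B$ is étale, $\widetilde{\mathcal W}$ is smooth over $B'$, and its fibre maps birationally to $W_{b'}$. All but finitely many points of $\Delta$ are good.

Over a good point, the tangent space to $\mathcal W_\Delta$ at a general point of $W_{b'}$ has the form
$$TW_{b'}\oplus\mathbf C\cdot(1,u),$$
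with a unique $u\in U$ orthogonal to $TW_{b'}$. One should think of $u$ as the normal velocity of $W_{b'}$. Writing $dA$ for the area form of $\Delta$, we have on $\mathcal W_\Delta$
$$\beta^{d+1}=(d+1)\,|u|^2\,dA\wedge\beta^d. \tag{2.0.1}$$

Let $\gamma\in\Lambda^{2d}U$ be the oriented Euclidean unit multivector tangent to the fibre. It is a smooth function on the part of $\widetilde{\mathcal W}$ over $\Delta$. Write $\nabla\gamma$ for its derivative along the fibres. The Gauss map of $W_{b'}$ is holomorphic, so its energy density times $\beta^d$ is a constant multiple of $\Gamma^*c_1(\mathcal O(1))\wedge\beta^{d-1}$, computed with the Fubini–Study metric. Hence over good points
$$\int_{W_{b'}}|\nabla\gamma|^2\,\beta^d\le C\,\kappa(W)\deg W. \tag{2.0.2}$$

The first lemma is a form of the first variation formula for a parametric integrand (cf. [Fe], §5.1). We give a proof that allows the fibres to be singular.

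**Lemma 2.1.** *Let $\Psi$ be a smooth function on $\Lambda^{2d}U-\{0\}$, positively homogeneous of degree one, and set*
$$\Phi(b')=\int_{W_{b'}}\Psi(\gamma)\,d\mathrm{vol},$$
*the volume being Euclidean. Then over good points $\Phi$ is smooth, and*
$$|d\Phi|^2\le C\,\kappa(W)\deg W\int_{W_{b'}}|u|^2\beta^d,$$
*where $C$ depends on $\Psi$ only through a bound for its second derivatives on the unit sphere.*

**Proof.** Write $\Psi_I$ and $\Psi_{IJ}$ for the partial derivatives of $\Psi$, and consider the smooth $2d$-form
$$\Theta=\sum_I\Psi_I(\gamma)\,dx^I$$
on $\widetilde{\mathcal W}$ over $\Delta$. On a fibre $dx^I=\gamma^I d\mathrm{vol}$. So by Euler's identity $\Phi$ is the fibre integral of $\Theta$. It is therefore smooth over good points, and for a real unit vector $v$ on the base,
$$d\Phi(v)=\int_{\widetilde W_{b'}}\iota_{\tilde v}\,d\Theta .$$

The integrand does not depend on the lift $\tilde v$ of $v$. At a general point we may thus take $\tilde v=(v,u_v)$ with $|u_v|=|u|$. On the fibre we then find
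$$\iota_{\tilde v}d\Theta=\sum_{I,J}\Psi_{IJ}(\gamma)\,\gamma^I\,\tilde v(\gamma^J)\,d\mathrm{vol}-\sum_I d\big(\Psi_I(\gamma)\big)\wedge\iota_{u_v}dx^I .$$
The first sum vanishes, because each $\Psi_J$ is homogeneous of degree zero. The second is bounded by $C|u||\nabla\gamma|\beta^d$. The lemma follows from the Cauchy–Schwarz inequality and (2.0.2). ∎

**Proposition 2.2.** *There is a constant $c_1$ such that, if $\rho<d<g$, then for every $N\ge1$*
$$\kappa(W)\,\big(\mathcal L_N^{d+1}\cdot\mathcal W_N\big)\ \ge\ c_1N^{2d+2}\deg W .$$

**Proof.** The class of $\mathcal L$ is represented by a semipositive form $\theta$ which is positive over $B^0$. So $\theta\ge c\beta$ over $\Delta$, and $p_N^*\theta\ge cN^2\beta$ there. It is therefore enough to show that
$$\kappa(W)\,\mathsf h\ge c,\qquad\text{where}\quad \mathsf h=\frac1{e\deg W}\int_{\mathcal W_\Delta}\beta^{d+1}. \tag{*}$$

For $a\in\Delta$, let $J_a$ act on $\Lambda^{2d}U$ through its exterior power, and put
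$$\Psi_a(p)=\frac{|J_ap-p|^2}{|p|}.$$
For decomposable $p$, this vanishes exactly when the corresponding plane is stable under $J_a$. As $\rho<d<g$, no plane is stable under all the $J_a$. By compactness of the Grassmannian,
$$\int_\Delta\Psi_a(p)\,dA(a)\ge c\quad\text{for every decomposable unit } p. \tag{2.2.1}$$

Let $\Phi_a$ be the function attached to $\Psi_a$ in Lemma 2.1, and for good $b$ set
$$\phi_a(b)=\frac1{e\deg W}\sum_{b'\mapsto b}\Phi_a(b').$$
The Euclidean volume of $W_{b'}$ is comparable to $\deg W$. So (2.2.1) and Fubini's theorem give a point $a\in\Delta$ for which the mean $\bar\phi_a$ of $\phi_a$ over $\Delta$ is at least a constant $c'$.

On the other hand $J_b\gamma=\gamma$ over $b$, and hence $\phi_a(b)\le C|a-b|^2$. Thus $\phi_a\le c'/2$ on the intersection of $\Delta$ with a disc of fixed radius about $a$. It follows that
$$\int_\Delta|\phi_a-\bar\phi_a|^2\,dA\ge c. \tag{2.2.2}$$

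Now Lemma 2.1, averaged over the $e$ sheets, together with (2.0.1) gives
$$\int_\Delta|d\phi_a|^2\,dA\le C\,\kappa(W)\,\mathsf h. \tag{2.2.3}$$
The function $\phi_a$ is bounded, is smooth off a finite set, and has square-integrable gradient. So it lies in the Sobolev space $W^{1,2}(\Delta)$. The Poincaré inequality, applied to (2.2.2) and (2.2.3), yields $(*)$. ∎

## §3. The Main Theorem.

We can now prove the general form of our result, in which $A$ is arbitrary.

**Theorem 3.1.** *There is a constant $C$ with the following property. Let $V\subsetneq A$ be a subvariety of dimension $d>\rho$. Then the points of $V$ of height at most $1/(C\,\omega(V))$ lie in a finite union of $\rho$-dimensional subvarieties of $V$, of total degree at most $C\,\omega(V)^{d-\rho}\deg V$.*

In view of Lemma 1.2, this contains Theorem 1. Most of the work goes into the following statement.

**Proposition 3.2.** *There is an integer $C_*$ with the following property. Let $W$ be isolated in degree $\delta$, with $\rho<\dim W<g$. Then some section of $L^{C_*\delta}$ vanishes at every point of $W$ of height at most $1/(C_*\delta)$, but does not vanish identically on $W$.*

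The proof occupies (3.3)–(3.6). A section of lower degree will do as well, since it can be multiplied by a section that does not vanish on $W$.

(3.3). Put $d=\dim W$ and $r=g-d$. Let $\Lambda\ge3g$ be a constant, and choose $N$ so that $k=N^2$ satisfies
$$\Lambda\delta\le k\le4\Lambda\delta .$$
Write $\mathcal W=\mathcal W_N$, and let $F$ be the pull-back of a point of $B$, so that $\mathcal L_N^d\cdot F\cdot\mathcal W=k^d\deg W$. By Lemma 1.6 and Proposition 2.2,
$$\mathcal L_N^{d+1}\cdot\mathcal W\ \ge\ \frac{c_1\Lambda}{3g^2}\,\big(\mathcal L_N^d\cdot F\cdot\mathcal W\big).$$
We fix $\Lambda$ so that the coefficient on the right exceeds $g(C_0+2)$.

Siu's criterion says that a difference $D_1-D_2$ of nef divisors in dimension $d+1$ is big if $D_1^{d+1}>(d+1)D_1^d\cdot D_2$ ([La], 2.2.15). So for some $q\ge1$ there is a non-zero section
$$\sigma\in H^0\big(\mathcal W,\ \mathcal L_N^q(-q(C_0+2)F)\big).$$
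After replacing $\sigma$ by a power, we may assume that its restriction to $W$ extends to a section $\tilde\sigma\in H^0(A,L^{kq})$.

Let $\Sigma$ be the set of points of $W$ of height at most $1/k$. By (1.3),
$$\deg P^*\mathcal L_N\le C_0+1\qquad\text{for } P\in\Sigma. \tag{3.3.1}$$
It suffices to find a section of degree at most $Ck$ which vanishes on $\Sigma$ but not on $W$. We may therefore assume:
$$\text{every section of } L^{2k} \text{ that vanishes on } \Sigma \text{ vanishes on } W. \tag{3.3.2}$$

We shall enlarge $B'$ freely. The scheme $\mathcal W$ remains integral when we do so, being flat over the base with geometrically integral generic fibre.

(3.4). We first show that $W$ has enough equations of bounded height. Let $E$ be the pull-back of $\pi_*\mathcal L_N^2$ to $B'$, and let $I\subset E$ be the subbundle with geometric generic fibre $I_{2k}(W)$.

**Lemma 3.4.1.** *There are a constant $M$ and a subbundle $I'\subset I$ with $\mu_{\min}(I')\ge-M$, such that the differentials of the elements of $I'_{\bar K}$ span the conormal space of $W$ at its generic point.*

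**Proof.** By (3.3.2), evaluation at finitely many points of $\Sigma$ embeds $E/I$ in a direct sum of bundles $P^*\mathcal L_N^2$. Writing $h=H_W(2k)$ for the rank of $E/I$, and $C_2=2C_0+2$, we get from (3.3.1) that $\deg(E/I)\le C_2h$.

Put $M=C_1+3^{n+2}(C_1+C_2)$. Let $I'$ be the part of the Harder–Narasimhan filtration of $I$ with slopes $\ge-M$, and let $m$ be the rank of $I/I'$. By (1.4.2),
$$-C_1(m+h)\le\deg(E/I')\le C_2h-Mm .$$
Hence $m\le3^{-n-2}h$, and Lemma 1.7 gives $m<H_W(k)$.

Suppose that the differentials fail to span. By Lemma 1.6 there is an $f\in I_k(W)$ whose differential lies outside their span at the generic point of $W$. For $s\in H^0(A,L^k)$ we have $d(fs)=s\,df$ along $W$. So $fs$ can belong to $I'_{\bar K}$ only if $s$ vanishes on $W$. This forces $m\ge H_W(k)$, a contradiction. ∎

Let $\Sigma'\subset\Sigma$ be the set of points at which the differentials of $I'_{\bar K}$ span a space of dimension $r$. The variety $W$ is smooth at these points.

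The other points of $\Sigma$ are easily dealt with. Choose $f_1,\dots,f_r\in I'_{\bar K}$ with generically independent differentials along $W$, and choose $s\in H^0(A,L)$ not vanishing on $W$. The expressions
$$s^{2k+1}\,\partial_j(f_i/s^{2k})$$
are regular sections of $L^{2k+1}$, equal to $s\,\partial_jf_i$ on $W$. A suitable $r\times r$ minor of this matrix is then a section
$$s_1\in H^0(A,L^{r(2k+1)})$$
which vanishes on $\Sigma-\Sigma'$ but not on $W$.

(3.5). Next we differentiate $\sigma$.

**Lemma 3.5.1.** *Put $C_3=g(M+C_2+\deg G)$. Then $\sigma|_W$ vanishes to order at least $q/C_3$ at every $P\in\Sigma'$.*

**Proof.** Let $f_1,\dots,f_r$ be local sections of $I'$. They vanish on $\mathcal W$, so by (1.4.1) the $\partial_jf_i$ are well-defined sections of $\mathcal L_N^2(\pi^*G)$ on $\mathcal W$. For indices $j_0<\dots<j_r$, consider the derivation
$$\varphi\longmapsto\det\begin{pmatrix}\partial_{j_0}\varphi&\cdots&\partial_{j_r}\varphi\\ \partial_{j_0}f_1&\cdots&\partial_{j_r}f_1\\ \vdots&&\vdots\\ \partial_{j_0}f_r&\cdots&\partial_{j_r}f_r\end{pmatrix}\Bigg|_{\mathcal W}.$$
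It kills the ideal of $\mathcal W$, since $\mathcal W$ is integral and the conormal space of $W$ has generic rank $r$. So it is an $\mathcal O_{B'}$-linear derivation of $\mathcal O_{\mathcal W}$ with values in
$$\mathcal M=\mathcal L_N^{2r}\big((r+1)\pi^*G\big).$$
These derivations are parametrized by the bundle $\mathcal D=(\Lambda^rI')^{\oplus\binom g{r+1}}$, which has $\mu_{\min}(\mathcal D)\ge-rM$. By Cramer's rule they span $T_PW$.

View $P$ as a section of $\mathcal W\to B'$, and let $T$ be the order of $\sigma|_W$ at $P$. In local trivializations, apply $T$ of the derivations to $\sigma$ and restrict the result to $P$. All derivatives of lower order vanish along $P$, so the outcome is independent of the trivializations. We obtain a homomorphism
$$\mathcal D^{\otimes T}\longrightarrow P^*\Big(\mathcal L_N^q\big(-q(C_0+2)F\big)\otimes\mathcal M^T\Big),$$
which is non-zero by the definition of $T$. Comparing slopes and using (3.3.1), we find
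$$-TrM\le-q+T\big(rC_2+(r+1)\deg G\big).$$
Since $r+1\le g$, this gives $q\le C_3T$. ∎

(3.6). It remains to pass from high multiplicity in degree $kq$ to simple vanishing in degree $Ck$. Put $T_0=\lceil q/C_3\rceil$, and let $\mathfrak b$ be the ideal sheaf generated by $I_k(W)$. Consider
$$D=\frac{d+1}{T_0}\operatorname{div}\tilde\sigma,\qquad \mathcal J=\mathcal J\big(\mathfrak b^{\,r-1/T_0}\cdot D\big).$$
At the generic point of $W$, the ideal $\mathfrak b$ is that of $W$ by Lemma 1.6, and $D$ is empty. Hence $\mathcal J$ is trivial there.

At $P\in\Sigma'$, choose local coordinates $x_1,\dots,x_d,y_1,\dots,y_r$ in which $W=\{y=0\}$. Let $v$ be the monomial valuation with $v(x_i)=1$ and $v(y_j)=T_0$. Its log discrepancy is $d+rT_0$. We have $v(\mathfrak b)\ge T_0$, and Lemma 3.5.1 shows that $v(\tilde\sigma)\ge T_0$. Therefore
$$\Big(r-\frac1{T_0}\Big)v(\mathfrak b)+v(D)\ \ge\ d+rT_0,$$
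and so $\mathcal J$ vanishes at $P$.

Now $D\equiv\ell L$ with $\ell\le gC_3k$. By Lemma 1.5 there is a section $s_2$ of degree at most $Ck$ which vanishes on $\Sigma'$ but not on $W$. The product $s_1s_2$ has the property required in (3.3), and Proposition 3.2 is proved. ∎

(3.7). Following [AV], we remove the hypothesis that the subvariety be isolated.

**Lemma 3.7.1.** *Let $V$ be a subvariety of dimension $>\rho$ which lies on a divisor in $|L^k|$, and put $\delta=C_*^gk$. Then some section of $L^\delta$ vanishes at all points of $V$ of height at most $1/\delta$, but not on $V$.*

**Proof.** Assume the contrary. Then every section of degree at most $\delta$ that vanishes at these points vanishes on $V$.

For $0\le j\le g$ put $\delta_j=C_*^jk$, and let $Z_j$ be the common zero locus of $I_{\delta_j}(V)$. We have a chain
$$A\supsetneq Z_0\supseteq Z_1\supseteq\dots\supseteq Z_g\supseteq V .$$
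Let $d_j$ be the largest dimension of a component of $Z_j$ containing $V$. These numbers are non-increasing and satisfy $\rho<d_j<g$, so $d_j=d_{j+1}$ for some $j$. Then $Z_j$ and $Z_{j+1}$ have a common component $W\supseteq V$, and $W$ is isolated in degree $\delta_j$.

Proposition 3.2 gives a section of $L^{\delta_{j+1}}$ which does not vanish on $W$, but vanishes at the points of $V$ of height at most $1/\delta$. By assumption it vanishes on $V$. This contradicts $W\subseteq Z_{j+1}$. ∎

(3.8). Finally, let $V$ be as in Theorem 3.1, and put $\delta=C_*^g\,\omega(V)$. Lemma 3.7.1 applies, with this same $\delta$, to every subvariety $V'\subseteq V$ of dimension $>\rho$. It shows that the points of $V'$ of height at most $1/\delta$ lie on a divisor of $V'$ of degree at most $\delta\deg V'$.

Start with $V$, and repeat this on each component $d-\rho$ times. We arrive at a union of $\rho$-dimensional subvarieties, of total degree at most $\delta^{d-\rho}\deg V$, containing all points of $V$ of height at most $1/\delta$. This proves Theorem 3.1. ∎

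## §4. Applications.

We deduce the two corollaries and then show that the bounds are sharp. Throughout this section $\rho=0$.

(4.1). **Proof of Corollary 2.** By Chardin's bound [Ch], $H_V(k)\le\binom{k+d}d\deg V$ for all $k\ge1$. On the other hand $h^0(A,L^k)=k^gL^g/g!$. Hence
$$\omega(V)\le C(\deg V)^{1/(g-d)},$$
and it remains to substitute this in Theorem 1. ∎

(4.2). **Proof of Corollary 3.** Suppose that a divisor $X\in|L^k|$ contains all the $P_i$, where $k<c\,m^{1/g}$. By the theorem of the square, the sum of the translates of $X$ by $P_1$ and by $-P_1$ belongs to $|L^{2k}|$. It contains the $m$ points $P_i-P_1$, whose heights are at most $c^2/k$.

Each component $V$ of this divisor has $\omega(V)\le2k$, and the degrees of the components add up to at most $2kL^g$. For small $c$, Theorem 1 therefore gives
$$m\le C(2k)^gL^g\le C(2c)^gL^g\,m .$$
This is impossible once $c$ is small enough. ∎

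**Example 4.3.** Fix $1\le d<g$. Let $V_1$ be the intersection of $g-d$ general members of $|L|$ through the origin, and put $V_N=[N]^{-1}V_1$. This is a smooth complete intersection of ample divisors, of positive dimension, so it is irreducible. We have
$$\omega(V_N)\le N^2,\qquad \deg V_N=N^{2(g-d)}\deg V_1,\qquad \mu(V_N)=\frac{\mu(V_1)}{N^2}.$$
Moreover $V_N$ contains the $N^{2g}$ points of order dividing $N$. So in Theorem 1 and Corollary 2, neither the height threshold nor the bound on the number of points can be improved by more than a constant factor.
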